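# Covariance, Stability and a Reverse Minkowski Theorem for Number Fields

Claude

*Autonomous unpublished manuscript*

This paper bounds the arithmetic cohomology of semi-stable bundles uniformly in the rank and in the number field. Over a field of degree $n$, a semi-stable bundle of rank $r$ and slope $-\frac n2\log t\le 0$ satisfies
$$h^0\le \tfrac76\,r\,\big(23\,t\,e^{-\pi t}\big)^n .$$
The factor $r$ and the exponent $\pi t$ are optimal. In degree zero we obtain $h^0\le\frac54\,r\,(0.71)^n$, whatever the discriminant. The proof rests on a new inequality for the determinant of the covariance of a theta series. The same inequality shows that a zeta integral attached to an arbitrary bundle is bounded, sharply, by the Dedekind zeta function.

## 1. A Determinant Inequality

### (1.1) Arithmetic Cohomology and Covariance

Let $F$ be a number field of degree $n$ and discriminant $\Delta_F$, with $r_1$ real and $r_2$ complex places. For an archimedean place $\tau$ put $N_\tau=[F_\tau:\mathbb R]$. We give $F_{\mathbb R}=\prod_\tau F_\tau$ the Lebesgue measure at real places and twice the Lebesgue measure at complex places. Then $F_{\mathbb R}/\mathcal O_F$ has volume $|\Delta_F|^{1/2}$.

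A *bundle* $E$ of rank $r$ is a projective $\mathcal O_F$-module of rank $r$, with a Hermitian norm on each $E_\tau=E\otimes_{\mathcal O_F} F_\tau$. It is a lattice in $E_{\mathbb R}=\prod_\tau E_\tau$ for the Euclidean form $(x,x)=\|x\|^2=\sum_\tau N_\tau|x_\tau|^2$. Write $\operatorname{Vol}(E)$ for its covolume and $E^*\subset E_{\mathbb R}$ for its dual lattice. Following [4] and [15], put
$$\theta(E)=\sum_{x\in E}e^{-\pi\|x\|^2},\qquad h^0(E)=\log\theta(E),\qquad h^1(E)=h^0(\omega_F\otimes E^\vee),$$
where $\omega_F$ is the inverse different with the standard norms. The degree and slope are
$$\deg E=\tfrac r2\log|\Delta_F|-\log\operatorname{Vol}(E),\qquad \mu(E)=\deg E/r .$$

Let $a=(a_\tau)$ be a family of positive definite Hermitian operators on the $E_\tau$. We write $E_a$ for the module $E$ with squared norms $x^*a_\tau x$. Thus $\deg E_a=\deg E-\frac12\sum_\tau N_\tau\log\det a_\tau$. The Riemann–Roch theorem, that is, Poisson summation, reads
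$$\theta(E_a)=e^{\deg E_a}\,|\Delta_F|^{-r/2}\sum_{U\in E^*}e^{-\pi(U,a^{-1}U)}.\tag{1}$$

Fix one archimedean place $\sigma$ for the whole paper.

**Definition.** *Let $X$ be the random element of $E$ which takes the value $x$ with probability $e^{-\pi\|x\|^2}/\theta(E)$. The covariance of $E$ at $\tau$ is the operator*
$$\Sigma_\tau(E)=2\pi\,\mathbb E[X_\tau X_\tau^*]$$
*on $E_\tau$. We put*
$$D(E)=\big(\theta(E)\det\Sigma_\sigma(E)\big)^{1/r}.$$
*For a family $a=(a_\tau)$ of positive scalars, we put $f_E(a)=a_\sigma^{-1}D(E_a)$.*

Covariance is the derivative of $h^0$ with respect to the metric. At $a=1$,
$$d\,h^0(E_a)=-\tfrac12\sum_\tau N_\tau\operatorname{tr}(\Sigma_\tau\,da_\tau),\qquad d\deg E_a=-\tfrac12\sum_\tau N_\tau\operatorname{tr}(da_\tau).\tag{2}$$

**Lemma.** (i) $0<\Sigma_\tau(E)\le 1$.

(ii) *If $a\le1$, then $\theta(E_a)\le e^{\deg E_a-\deg E}\,\theta(E)$.*

(iii) *If $E'\subset E$ is a saturated subbundle, then $h^0(E)\le h^0(E')+h^0(E/E')$.*

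*Proof.* Since $E$ spans $E_\tau$, the covariance is positive definite. The sum in (1) increases with $a$. This gives (ii), and with (2) it gives $\Sigma_\tau\le1$.

By Poisson summation, the Gaussian sum over any translate of $E'$ in $E'_{\mathbb R}$ is at most $\theta(E')$. Summing over the cosets of $E'$ in $E$ gives (iii). ∎

### (1.2) Fourth Cumulants

Let $\Lambda$ be a lattice in a real vector space and $H$ a positive definite quadratic form. Let $\xi\in\Lambda$ be random, with probabilities proportional to $e^{-H}$. It has mean zero. For real linear forms $l_1,\dots,l_4$, evaluated at $\xi$, put
$$K(l_1l_2l_3l_4)=\operatorname{Cov}(l_1l_2,\,l_3l_4)-\mathbb E[l_1l_3]\,\mathbb E[l_2l_4]-\mathbb E[l_1l_4]\,\mathbb E[l_2l_3].$$
This is the fourth cumulant. It is symmetric and multilinear, so it defines a linear functional $K$ on quartic forms.

For a complex random variable $z$, write $\operatorname{Var}z=\mathbb E|z-\mathbb Ez|^2$. For a matrix $B$, let $|B|$ be the Hilbert–Schmidt norm.

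**Lemma.** (i) *$K(q^2)\ge0$ for every real quadratic form $q$.*

(ii) *Let $u,w$ be real-linear functions of $\xi$ with values in $\mathbb C^r$. Let $P>0$ be Hermitian, and put $B=P^{1/2}\,\mathbb E[wu^*]\,P^{-1/2}$. Then*
$$\operatorname{Var}(u^*w)\le\operatorname{Cov}\big(w^*Pw,\;u^*P^{-1}u\big)+\operatorname{tr}\big(\mathbb E[uu^*]\,\mathbb E[ww^*]\big)-|B|^2 .$$

(iii) *For every bundle $E$, the function $f_E(a)$ is non-increasing in each $a_\tau$.*

*Proof.* (i) Let $\xi'$ be an independent copy of $\xi$, and put $\xi_\pm=\xi\pm\xi'$. The pair $(\xi_+,\xi_-)$ runs over all pairs congruent modulo $2\Lambda$, with weight $e^{-H(\xi_+)/2}e^{-H(\xi_-)/2}$. Given their common class in $\Lambda/2\Lambda$, the two are therefore independent and identically distributed. Hence
$$\operatorname{Cov}\big(q(\xi_+),q(\xi_-)\big)=\operatorname{Var}\big(\mathbb E[q(\xi_+)\mid\text{class}]\big)\ge0 .$$
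The vectors $\xi_+$ and $\xi_-$ are uncorrelated, and cumulants of independent variables add. So the left side equals $2K(q^2)$.

(ii) Replacing $w$ by $P^{1/2}w$ and $u$ by $P^{-1/2}u$, we may assume $P=1$. Lagrange's identity
$$|w|^2|u|^2-|u^*w|^2=\sum_{i<j}|w_iu_j-w_ju_i|^2$$
writes the left side as a sum of squares of real quadratic forms. By (i), $K(|u^*w|^2)\le K(|w|^2|u|^2)$.

Put $B'_{ij}=\mathbb E[w_iu_j]$. The definition of $K$ gives
$$K(|w|^2|u|^2)=\operatorname{Cov}(|w|^2,|u|^2)-|B|^2-|B'|^2,$$
$$K(|u^*w|^2)=\operatorname{Var}(u^*w)-\operatorname{tr}\big(\mathbb E[uu^*]\,\mathbb E[ww^*]\big)-\sum_{i,j}B'_{ij}\overline{B'_{ji}} .$$
The last sum is at most $|B'|^2$, and (ii) follows.

(iii) For real linear forms $l,l'$, part (i) gives
$$\operatorname{Cov}(l^2,l'^2)=K\big((ll')^2\big)+2\,\mathbb E[ll']^2\ge0 .$$
Let $\mathbb E_a$ denote expectation for the bundle $E_a$, and take norms and adjoints in $E$. For $e\in E_\sigma$,
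$$\frac{\partial}{\partial a_\tau}\,\mathbb E_a|e^*X_\sigma|^2=-\pi N_\tau\operatorname{Cov}\big(|e^*X_\sigma|^2,|X_\tau|^2\big)\le0 .$$
So the operator $a_\sigma^{-1}\Sigma_\sigma(E_a)=2\pi\,\mathbb E_a[X_\sigma X_\sigma^*]$ is non-increasing in $a_\tau$. So is $\theta(E_a)$. ∎

*Remark.* The duplication argument in (i) is the one used for lattice Gaussians by Regev and Stephens-Davidowitz [10], who obtain the case $q=ll'$. The device goes back to Ginibre [5].

### (1.3) Geodesics

Fix a bundle $E$ and a number $\varepsilon>0$. For a Hermitian operator $b\ge\varepsilon$ on $E_\sigma$, let $\tilde b$ act on $E_{\mathbb R}$ as $b$ at $\sigma$ and as $\varepsilon$ at the other places. For $x\in F_{\mathbb R}/\mathcal O_F$ put
$$\Theta(b,x)=\sum_{X\in E}\ \sum_{U\in E^*}e^{-\pi\|X\|^2-\pi(U,\tilde bU)+2\pi i(U,xX)}.\tag{3}$$
Poisson summation in $U$, or else in $X$, turns this into a sum of positive terms:
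$$\Theta=\operatorname{Vol}(E)\,(\det\nolimits_{\mathbb R}\tilde b)^{-1/2}\sum_{X,Y\in E}e^{-\pi\|X\|^2-\pi(Y+xX,\ \tilde b^{-1}(Y+xX))},\tag{4}$$
$$\Theta=\operatorname{Vol}(E)^{-1}\sum_{U,Y\in E^*}e^{-\pi(U,\tilde bU)-\pi\|Y+\bar xU\|^2}.\tag{5}$$

Let $A(b,x)>0$ be the mean of $2\pi X_\sigma X_\sigma^*$ for the weights in (4). All other expectations in (1.3) and (1.4) refer to the weights in (5), to which Lemma (1.2) applies. Put
$$\kappa=2/N_\sigma,\qquad u=\sqrt{\pi N_\sigma}\,U_\sigma,\qquad v=\sqrt{\pi N_\sigma}\,(Y+\bar xU)_\sigma,\qquad C(b,x)=\mathbb E[uu^*].$$
The weights in (5) are $e^{-H}$, where $H=u^*bu+v^*v+{}$terms from the other places. In particular $\nabla_b\log\Theta=-C$.

Now replace $\|X\|^2$ in (3) by $(X,aX)$, repeat the two Poisson summations, and differentiate in $a_\sigma$ at $a=1$. Comparing the results gives
$$A=1-\kappa\,\mathbb E[vv^*].\tag{6}$$

The terms $U=0$ of (5) sum to $\theta(E)$. Together with (3), this shows that
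$$\theta(E)\le\Theta(b,x)\le m\,\theta(E),\qquad m:=\sum_{U\in E^*}e^{-\pi\varepsilon\|U\|^2}.\tag{7}$$

The $\mathbb Q$-span of $E^*$ is an $r$-dimensional $F$-vector space, on which $\alpha\in F$ acts as $\bar\alpha$, and it injects into $E_\sigma$. So $U_\sigma\ne0$ for every non-zero $U\in E^*$. Put $G=\Sigma_\sigma(E)$. Dominated convergence in (3) and in its derivative with respect to $a_\sigma$ gives
$$\Theta(b,x)\to\theta(E),\qquad A(b,x)\to G\tag{8}$$
uniformly in $x$, as the least eigenvalue of $b$ tends to infinity.

**Definition.** *A geodesic at $x$ is a path $b(\lambda)\ge\varepsilon$, $0\le\lambda\le1$, with $\dot b>0$, such that $P=\dot b^{-1}$ satisfies*
$$\dot P=-C(b,x).$$

This is the Euler–Lagrange equation of the Lagrangian
$$S=\log\det\dot b+\log\Theta(b,x).$$
The quantity $S$ is constant along a geodesic, since $\dot S=\operatorname{tr}(\dot bC)-\operatorname{tr}(C\dot b)=0$.

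**Lemma.** *Let $b$ be a geodesic at $x$. Let $\delta(\lambda)$ be any smooth path of $F_\sigma$-linear operators on $E_\sigma$, and let $c\in\mathbb R$. Put*
$$w=\delta u+cv,\qquad J=P^{1/2}\dot\delta P^{1/2},\qquad B=P^{1/2}\,\mathbb E[wu^*]\,P^{-1/2}.$$
*Then*
$$\operatorname{Var}(u^*w)-|J|^2\ \le\ -\frac{d}{d\lambda}\,\mathbb E[w^*Pw]-|J-B|^2.\tag{9}$$

*Proof.* We have $\dot H=u^*P^{-1}u$, $\dot P=-\mathbb E[uu^*]$ and $\dot w=\dot\delta u$. Therefore
$$\frac d{d\lambda}\mathbb E[w^*Pw]=-\operatorname{Cov}(w^*Pw,\,u^*P^{-1}u)-\operatorname{tr}\big(\mathbb E[uu^*]\,\mathbb E[ww^*]\big)+2\operatorname{Re}\operatorname{tr}(JB^*).$$
Add the inequality of Lemma (1.2)(ii). The covariance and the trace cancel, and what remains on the right is $2\operatorname{Re}\operatorname{tr}(JB^*)-|B|^2=|J|^2-|J-B|^2$. ∎

**Proposition.** *For every $R>0$ and every $x\in F_{\mathbb R}/\mathcal O_F$, there is exactly one geodesic at $x$ with $b(0)=\varepsilon$ and $b(1)=\varepsilon+RG$. It depends smoothly on $x$, and it satisfies*
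$$m^{-1}RG\le\dot b\le mRG,\qquad \dot b(1)\ge RG .$$

*Proof.* Write $b=\varepsilon+Ry$. The problem becomes
$$\frac d{d\lambda}\,\dot y^{-1}=-R\,C(\varepsilon+Ry,x),\qquad y(0)=0,\quad y(1)=G,\quad \dot y>0.\tag{10}$$
It makes sense for $R=0$ too, and then its only solution is $y=\lambda G$.

*A priori bounds.* For any solution, $\dot y$ is non-decreasing, so $\dot y(0)\le G\le\dot y(1)$. The product $\Theta\det\dot y$ is constant, so (7) gives $\det\dot y(1)\le m\det\dot y(0)$.

Thus the eigenvalues of $G^{-1}\dot y(0)$ are at most $1$ and have product at least $1/m$. Those of $G^{-1}\dot y(1)$ are at least $1$ and have product at most $m$. It follows that $m^{-1}G\le\dot y\le mG$ throughout.

Consequently, for each $R_1$, the set $\mathcal X$ of triples $(R,x,\dot y(0))$ that give a solution of (10) with $0\le R\le R_1$ is compact.

*Non-degeneracy.* We show that the map $\dot y(0)\mapsto y(1)$ has invertible derivative at every solution. For $R=0$ it is the identity.

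For $R>0$, an element of the kernel gives a Hermitian solution $\delta$ of the linearized equation
$$\frac d{d\lambda}(P\dot\delta P)=dC(\delta),\qquad\delta(0)=\delta(1)=0,$$
where $dC(\delta)$ is the derivative of $C$ in the direction $\delta$. Note that $\operatorname{tr}(\delta\,dC(\delta))=-\operatorname{Var}(u^*\delta u)$. Pairing the equation with $\delta$ and integrating by parts gives
$$\int_0^1|J|^2\,d\lambda=\int_0^1\operatorname{Var}(u^*\delta u)\,d\lambda .$$
Now integrate (9) with $c=0$. The left side and the boundary terms vanish, so $J=B$. This says $\dot\delta=\delta CP^{-1}$. Since $\delta(0)=0$, we get $\delta=0$.

*Conclusion.* By the implicit function theorem, the projection $\mathcal X\to[0,R_1]\times F_{\mathbb R}/\mathcal O_F$ is a local homeomorphism with smooth local sections. Since $\mathcal X$ is compact and the base is connected, it is a finite covering. It has one sheet over $R=0$, hence one sheet everywhere. ∎

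### (1.4) The Inequality

The second variation of these geodesics with respect to $x$ gives the following.

**Proposition.** *For every $\varepsilon>0$,*
$$|\Delta_F|^{-1/2}\int_{F_{\mathbb R}/\mathcal O_F}\big(\Theta(\varepsilon,x)\det A(\varepsilon,x)\big)^{1/r}dx\ \le\ D(E).\tag{11}$$

*Proof.* Fix $R$, and let $b(\lambda,x)$ be the family of geodesics from (1.3). The Lagrangian $S$ is then a smooth function of $x$ alone.

Put $z=\bar x_\sigma$. If $\sigma$ is complex, let $\partial$ and $\bar\partial$ be the Wirtinger derivatives in $z$. If $\sigma$ is real, let both denote $\partial/\partial z$. In either case
$$\bar\partial(v^*v)=\kappa\,u^*v,\qquad \partial\bar\partial(v^*v)=\kappa\,u^*u .$$

Apply Lemma (1.3) with $\delta=\bar\partial b$ and $c=\kappa$. Then $\bar\partial H=u^*w$ and $\partial\bar\partial H=u^*(\partial\bar\partial b+\kappa)u$. Differentiating $S$ once gives
$$\bar\partial S=\operatorname{tr}(P\dot\delta)-\mathbb E[u^*w]=\operatorname{tr}(J-B).$$
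Differentiating again, and using $\dot P=-C$, gives
$$\begin{aligned}\partial\bar\partial S&=\operatorname{tr}(P\,\partial\bar\partial\dot b)-|J|^2+\operatorname{Var}(u^*w)-\operatorname{tr}\big(C(\partial\bar\partial b+\kappa)\big)\\&=\frac d{d\lambda}\operatorname{tr}\big(P(\partial\bar\partial b+\kappa)\big)+\operatorname{Var}(u^*w)-|J|^2 .\end{aligned}$$
By Cauchy–Schwarz, $|J-B|^2\ge|\bar\partial S|^2/r$. So (9) yields
$$\partial\bar\partial S+\frac1r|\bar\partial S|^2\le\frac d{d\lambda}\Big(\operatorname{tr}\big(P(\partial\bar\partial b+\kappa)\big)-\mathbb E[w^*Pw]\Big).$$

The left side does not depend on $\lambda$. At $\lambda=0$ and $\lambda=1$ the operator $b$ does not depend on $x$, so $\partial\bar\partial b=0$ and $w=\kappa v$ there. By (6), the expression in brackets then equals $\kappa\operatorname{tr}(PA)$. Put $\ell=e^{S/r}$ and integrate in $\lambda$:
$$r\,\partial\bar\partial\ell\le\kappa\,\ell\,\big[\operatorname{tr}(PA)\big]_{\lambda=0}^{\lambda=1}.$$
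The integral of $\partial\bar\partial\ell$ over the torus is zero. Hence
$$\int\ell\operatorname{tr}(PA)\big|_{\lambda=0}\,dx\ \le\ \int\ell\operatorname{tr}(PA)\big|_{\lambda=1}\,dx.\tag{12}$$

By the definition of $S$ we have $\det(\ell P)=\Theta$. By the inequality of the means, the integrand on the left of (12) is at least $r\,(\Theta(\varepsilon,x)\det A(\varepsilon,x))^{1/r}$.

On the right we let $R\to\infty$. All error terms below are uniform in $x$. From $P(1)\le(RG)^{-1}$ and (8),
$$\operatorname{tr}(PA)\big|_{\lambda=1}\le\frac{r+o(1)}R .$$
Next,
$$\ell\,\Theta^{-1/r}=(\det\dot b)^{1/r}\le\tfrac1r(\det G)^{1/r}\operatorname{tr}(G^{-1}\dot b),$$
and integrating in $\lambda$ gives
$$\ell\int_0^1\Theta(b(\lambda),x)^{-1/r}d\lambda\le R\,(\det G)^{1/r}.$$
Since $b(\lambda)\ge\lambda RG/m$, the integral tends to $\theta(E)^{-1/r}$ by (7) and (8). So $\ell\le(1+o(1))\,R\,D(E)$.

The integrand on the right of (12) is therefore at most $(r+o(1))\,D(E)$. This proves (11). ∎

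For a non-zero ideal $\mathfrak d\subset\mathcal O_F$, put $\varphi(\mathfrak d)=\#(\mathcal O_F/\mathfrak d)^\times$, with $\varphi(\mathcal O_F)=1$. We give $\mathfrak dE$ the norms of $E$. For $y\in F_{\mathbb R}$, write $|y|^2$ for the family $(|y_\tau|^2)$.

**Theorem.** (Determinant Inequality) *For every bundle $E$ and every family $a$ of positive scalars,*
$$f_E(a)\ \ge\ e^{-\mu(E)}\sum_{\mathfrak d}\varphi(\mathfrak d)\int_{F_{\mathbb R}}f_{\mathfrak dE}\big(a+|y|^2\big)\,dy.\tag{13}$$
*Equality holds if $E$ has rank one.*

*Proof.* Replacing $E$ by $E_a$ and $y$ by $y/\sqrt a$, we may assume $a=1$. We let $\varepsilon\to0$ in (11) and collect the contributions of the rational points of the torus.

Let $\alpha\in F$, and let $\mathfrak d$ be the annihilator of its class in $F/\mathcal O_F$. Put $x=\alpha+\sqrt\varepsilon\,y$ and $b=\varepsilon$ in (4). The vector $W=Y+\alpha X$ lies in a fixed lattice. The exponent is $-\pi$ times
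$$\|X\|^2+\|W/\sqrt\varepsilon+yX\|^2\ \ge\ c_y\big(\|X\|^2+\|W\|^2/\varepsilon\big),$$
for some $c_y>0$ independent of $\varepsilon$.

By dominated convergence, only the terms with $W=0$ survive as $\varepsilon\to0$. These correspond to the $X\in E$ with $\alpha X\in E$, that is, to $X\in\mathfrak dE$. The same holds for the sum defining $A$. Therefore
$$\varepsilon^{n/2}\big(\Theta\det A\big)^{1/r}\longrightarrow\operatorname{Vol}(E)^{1/r}f_{\mathfrak dE}(1+|y|^2).$$

Take finitely many classes $\alpha$, and let $y$ range over a bounded set. For small $\varepsilon$ the corresponding regions embed disjointly in the torus, and $dx=\varepsilon^{n/2}dy$. Exactly $\varphi(\mathfrak d)$ classes have annihilator $\mathfrak d$, and $\operatorname{Vol}(E)^{1/r}|\Delta_F|^{-1/2}=e^{-\mu(E)}$. Fatou's lemma, followed by monotone convergence, gives (13).

In rank one, $f_E(a)=2\pi\sum_X|X_\sigma|^2e^{-\pi(X,aX)}$. For $X\ne0$ we have
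$$\int_{F_{\mathbb R}}e^{-\pi\|yX\|^2}dy=\prod_\tau|X_\tau|^{-N_\tau},$$
$$\sum_{\mathfrak d:\ X\in\mathfrak dE}\varphi(\mathfrak d)=[E:\mathcal O_FX]=e^{\deg E}\prod_\tau|X_\tau|^{N_\tau}.$$
So the two sides of (13) agree term by term. ∎

*Remarks.* (1) No stability is assumed in this theorem.

(2) The last step is the usual unfolding of the constant term of an Eisenstein series on $\mathrm{GL}_2$. In rank one, (11) is simply the computation of a constant Fourier coefficient. In higher rank the integrand is not linear in the theta series, and the geodesics take the place of that computation.

## 2. Zeta Functions and Uniform Vanishing

### (2.1) A Sharp Zeta Inequality

Let $\operatorname{Pic}(F)$ be the group of isometry classes of bundles of rank one, with a Haar measure $dL$. Its degree zero subgroup is compact. By Tate's thesis [14], in the form given in [4], the integral
$$\xi_F(s)=\int_{\operatorname{Pic}(F)}\big(e^{h^0(L)}-1\big)\,e^{-s\deg L}\,dL,\qquad s>1,$$
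is a constant multiple of
$$\big(\pi^{-s/2}\Gamma(s/2)\big)^{r_1}\big((2\pi)^{-s}\Gamma(s)\big)^{r_2}\zeta_F(s).$$
Up to a constant and the factor $|\Delta_F|^{s/2}$, it is the rank one case of the zeta functions of [15].

**Definition.** *For a bundle $E$ of any rank and $s>1$, put*
$$Z(E,s)=\int_{\operatorname{Pic}(F)}D(E\otimes L)\,e^{-s\deg L}\,dL .$$

As $\deg L\to-\infty$, the function $D(E\otimes L)$ decays doubly exponentially. As $\deg L\to+\infty$, formula (1) and its derivative show that $\Sigma_\sigma(E\otimes L)\to1$ and that
$$D(E\otimes L)\sim|\Delta_F|^{-1/2}\,e^{\mu(E)+\deg L}.\tag{14}$$
Both estimates are uniform, because the degree zero subgroup is compact. So $Z(E,s)$ converges and is continuous for $s>1$.

Suppose that $\Sigma_\sigma(E\otimes L)$ is a scalar for every $L$. By (2), $D(E\otimes L)$ is then the derivative of $\theta(E\otimes L)^{1/r}$ with respect to $\deg L$, when only the norm of $L$ at $\sigma$ varies. Integration by parts gives
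$$Z(E,s)=s\int_{\operatorname{Pic}(F)}\big(e^{h^0(E\otimes L)/r}-1\big)\,e^{-s\deg L}\,dL.\tag{15}$$
In particular, $Z(\mathcal O_F,s)=s\,\xi_F(s)$.

**Theorem.** (Zeta Inequality) *For every bundle $E$ over every number field, and every integer $k\ge2$,*
$$Z(E,k)\ \le\ k\,\xi_F(k)\,e^{k\mu(E)}.$$
*Equality holds for $E=L_0^{\oplus r}$, where $L_0$ is any bundle of rank one.*

*Proof.* With $a=1$, inequality (13) has the form
$$D(E)\ge e^{-\mu(E)}\int D(E\otimes L')\,d\nu(L').$$
Here $\nu$ is a positive measure on $\operatorname{Pic}(F)$ which does not depend on $E$ or on its rank.

Apply this to $E\otimes L$, multiply by $e^{-s\deg L}$, and integrate over $L$. We obtain
$$Z(E,s)\ge e^{-\mu(E)}\,c(s)\,Z(E,s+1),\qquad c(s)=\int e^{(s+1)\deg L'}d\nu(L').$$
For $E=\mathcal O_F$ this is an equality, so $c(s)=Z(\mathcal O_F,s)/Z(\mathcal O_F,s+1)$. Hence the ratio
$$Q(s)=\frac{Z(E,s)}{e^{s\mu(E)}\,Z(\mathcal O_F,s)}$$
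satisfies $Q(s+1)\le Q(s)$ for all $s>1$.

By (14), the numerator and the denominator have the same leading singularity at $s=1$. So $Q(s)\to1$ as $s\downarrow1$. By continuity, $Q(k)\le1$ for $k=2,3,\dots$.

Finally, $D(L_0^{\oplus r}\otimes L)=D(L_0\otimes L)$, which gives the case of equality. ∎

*Remark.* If the isometry group of $E$ acts irreducibly on $E_\sigma$, then (15) applies. For such $E$ of degree zero, the theorem says that, at every integer $k\ge2$, the Mellin transform of $e^{h^0(E\otimes L)/r}-1$ is at most the corresponding transform for $\mathcal O_F^r$.

### (2.2) Stability and Isotropy

For integers $k\ge1$ put
$$\alpha_k=\frac{(k+1)^{(k+1)/2}}{k^{k/2}}\cdot\frac{\Gamma(1+k/2)}{\pi^{k/2}},\qquad\beta_k=\frac{(k+1)^{k+1}}{k^k}\cdot\frac{k!}{(2\pi)^k},\qquad\gamma_k=\alpha_k^{r_1}\beta_k^{r_2}.$$

**Proposition.** *For every bundle $E$ and every integer $k\ge1$,*
$$\big(\det\Sigma_\sigma(E)\big)^{1/r}\le(k+1)\,\gamma_k\,e^{k\mu(E)}.\tag{16}$$

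*Proof.* Let $a_\tau=1/(k+1)$ for all $\tau$. Keep only the term $\mathfrak d=\mathcal O_F$ in (13), and iterate $k$ times:
$$f_E(a)\ge e^{-k\mu(E)}\int_{F_{\mathbb R}^k}f_E\big(a+|y_1|^2+\dots+|y_k|^2\big)\,dy_1\cdots dy_k .$$

Put $\rho=k/(k+1)$. Restrict the integral to the region where $\sum_j|y_{j,\tau}|^2\le\rho$ for every $\tau$. On this region the integrand is at least $f_E(1)=D(E)$, by Lemma (1.2)(iii). The region is a product of balls, so
$$f_E(a)\ge e^{-k\mu(E)}\,D(E)\left(\frac{(\pi\rho)^{k/2}}{\Gamma(1+k/2)}\right)^{r_1}\left(\frac{(2\pi\rho)^k}{k!}\right)^{r_2}.$$

On the other hand, Lemma (1.1)(i) and (ii) give
$$f_E(a)\le(k+1)\,\theta(E_a)^{1/r}\le(k+1)^{1+n/2}\,\theta(E)^{1/r}.$$
Compare the two bounds and cancel $\theta(E)^{1/r}$. ∎

A bundle $E$ is *semi-stable* if $\mu(E')\le\mu(E)$ for every non-zero subbundle $E'$. It is *stable* if the inequality is strict whenever $E'$ has smaller rank. We use three standard facts (Stuhler [13], Grayson [6]; see also [15, §2.1]).

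(a) The space of semi-stable bundles of given rank and degree is compact.

(b) A bundle has only finitely many saturated subbundles with slope above a given bound. Hence a stable bundle remains stable after a small change of its norms.

(c) If $E$ is semi-stable and $E'$ is a proper non-zero saturated subbundle of the same slope, then $E'$ and $E/E'$ are semi-stable of that slope.

**Proposition.** *For every semi-stable bundle $E$ of rank $r$ and every integer $k\ge1$,*
$$h^0(E)\le\Big(1+\frac1k\Big)\,r\,\gamma_k\,e^{k\mu(E)}.\tag{17}$$

*Proof.* We use induction on $r$. Fix $c>(1+1/k)\gamma_k$, and consider
$$g(E)=h^0(E)-c\,r\,e^{k\mu(E)}$$
on the space of semi-stable bundles of rank $r$ and all degrees. It suffices to prove $g\le0$.

Every such bundle is obtained from one of degree zero by scaling. By (a), $h^0\to0$ uniformly as $\mu\to-\infty$. By (a) and Lemma (1.1)(ii), $g\to-\infty$ uniformly as $\mu\to+\infty$. So if $g$ is positive somewhere, it attains a positive maximum at some $E$.

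Suppose that $E$ is not stable. Then (c), Lemma (1.1)(iii) and the induction hypothesis give $g(E)\le0$, a contradiction. This case does not occur when $r=1$.

So $E$ is stable. By (b), $E_a$ is semi-stable for all families of Hermitian operators $a$ near $1$. Thus $a=1$ is a critical point of $g(E_a)$. By (2), the covariance of $E$ is then a scalar:
$$\Sigma_\sigma(E)=c\,k\,e^{k\mu(E)}.$$
Since $ck>(k+1)\gamma_k$, this contradicts (16). ∎

*Remark.* The plan of maximizing over semi-stable lattices, treating the boundary by induction and the interior by a first order condition, is due to Shapira and Weiss [12] and to Regev and Stephens-Davidowitz [11]. The new input is (16).

### (2.3) The Reverse Minkowski Theorem for Number Fields

It remains to choose $k$. The duplication formula for $\Gamma$ gives
$$\frac{\beta_k}{\alpha_k^2}=\frac{\Gamma(\frac{k+1}2)}{\sqrt\pi\,\Gamma(1+\frac k2)}\le1,$$
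so $\gamma_k\le\alpha_k^n$. For $k=4$ we have
$$\alpha_4=\frac{5^{5/2}}{8\pi^2}<0.71,\qquad\beta_4=\frac{5^5\cdot 24}{4^4\,(2\pi)^4}<0.19 .$$

Now let $\mu(E)=-\frac n2\log t$ with $t\ge1$, so that $e^{k\mu(E)}=t^{-kn/2}$. Take $k=\lfloor2\pi t\rfloor\ge6$, and put $z=k/2$. Then $0\le\pi t-z<\frac12$. From $\log x\le x-1$ we get
$$\Big(\frac z{e\pi t}\Big)^z\le\exp\Big(-\pi t+\frac{(\pi t-z)^2}{\pi t}\Big)\le e^{-\pi t+1/(4\pi)}.$$
Stirling's bound is $\Gamma(1+z)\le\sqrt{2\pi z}\,(z/e)^ze^{1/(12z)}$. Together with $(1+1/k)^k\le e$, it gives
$$\alpha_k\,t^{-k/2}\le\sqrt{e(2\pi+1)t}\cdot\pi\sqrt{2t}\cdot e^{1/36+1/(4\pi)}\,e^{-\pi t}\le23\,t\,e^{-\pi t}.$$

For a lower bound, the bundle $(\mathcal O_F^r)_t$ is semi-stable of slope $-\frac n2\log t$. The elements $\pm1\in\mathcal O_F$ alone give it $h^0\ge r\log(1+2e^{-\pi nt})\ge re^{-\pi nt}$.

Finally, if $E$ is semi-stable, then $\omega_F\otimes E^\vee$ is semi-stable of slope $\log|\Delta_F|-\mu(E)$. With (17), these observations prove the following.

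**Main Theorem.** *Let $F$ be any number field, of degree $n$. Let $E$ be a semi-stable bundle of any rank $r$ over $F$.*

(1) *If $\deg E\le0$, then*
$$h^0(E)\le\tfrac54\,r\,(0.71)^{r_1}(0.19)^{r_2}\le\tfrac54\,r\,(0.71)^n .$$

(2) *If $\mu(E)=-\frac n2\log t$ with $t\ge1$, then*
$$h^0(E)\le\tfrac76\,r\,\big(23\,t\,e^{-\pi t}\big)^n .$$
*For all $F$, $r$ and $t\ge1$, some semi-stable bundle of this rank and slope has $h^0\ge r\,e^{-\pi nt}$.*

(3) *The bound in (1) holds for $h^1(E)=h^0(E)-\deg E+\frac r2\log|\Delta_F|$ if $\mu(E)\ge\log|\Delta_F|$. The bound in (2) holds for $h^1(E)$ if $\mu(E)=\log|\Delta_F|+\frac n2\log t$ with $t\ge1$.*

**Corollary.** *Let $E$ be semi-stable of rank $r$ and degree $0$. For every $R>0$,*
$$\#\{x\in E:\ \|x\|^2\le Rn\}\le e^2\,r^R\Big(48+\frac{24\log r}n\Big)^{Rn}.$$

*Proof.* Let $t\ge1$ solve $e^{\pi t}=24\,t\,r^{1/n}$. A solution exists because $e^\pi<24$, and it satisfies $t\le2+\frac1n\log r$. Part (2) gives $h^0(E_t)\le2$. The number of vectors in question is therefore at most $e^{\pi tRn}\theta(E_t)\le e^2r^R(24t)^{Rn}$. ∎

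For comparison, $\mathcal O_F^r$ contains at least $\binom r{\lfloor R\rfloor}$ such vectors. So the power of $r$ is optimal when $R$ is an integer.

*Remarks.* (1) Weng [16, §2.2] introduced the maximal value $M_F(r,d)$ of $h^0$ on the moduli space of semi-stable bundles of rank $r$ and degree $d$. Building on the rank one estimates of van der Geer–Schoof [4] and Groenewegen [7], he proved the effective vanishing theorem
$$h^0(E)\le\frac{3^{rn}}{1-\frac{\log3}\pi}\,e^{-\pi nt}\qquad\text{for } t\ge r.$$
This estimate uses only the length of the shortest vector. The same is true of the bounds that follow from Banaszczyk's inequalities [1] (see [2]), and those too need $t$ of order $r$.

The Main Theorem holds from $t=1$ on. For $d=-\frac{rn}2\log t\le0$ it gives
$$-\pi t\ \le\ \frac1n\log\frac{M_F(r,d)}r\ \le\ -\pi t+\log(27t),$$
uniformly in $F$ and $r$. In particular, $h^0\le1$ already in degree zero when $r\le\frac45(1.4)^n$. When $\log r/n\to\infty$, the least $t$ which forces $h^0\le1$ is $(1+o(1))\frac{\log r}{\pi n}$.

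(2) For $F=\mathbb Q$, the reverse Minkowski theorem of Regev and Stephens-Davidowitz [11] gives $\theta(E)\le\frac32$ for $t\ge100(\log r+2)^2$. Letwin, Reis and Rothvoss [9] have since derived scale-dependent bounds from strongly log-concave measures.

Theorems of this kind assume a lower bound on the determinants of all $\mathbb Z$-sublattices. Applied to the $\mathbb Z$-lattice underlying $E$, they cannot give less than the value of $h^0$ at the cubic lattice with the same rank and covolume. That value is at least $rn\exp(-\pi t|\Delta_F|^{1/n})$. Along a tower of fields with bounded root discriminant, it grows linearly in $n$, whereas the bound above decreases exponentially.

(3) For an arbitrary bundle, let $\mu_1,\dots,\mu_r$ be the Harder–Narasimhan slopes, counted with multiplicity. Lemma (1.1)(iii) and (17) give
$$h^0(E)\le\Big(1+\frac1k\Big)\gamma_k\sum_ie^{k\mu_i}\qquad\text{for every }k\ge1.$$

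(4) The exact value of $M_F(r,d)$ is not determined here. For $F=\mathbb Q$, it is asked in [11] whether the cubic lattice attains the maximum at every slope; see [3] and [8] for related cases. We do not settle that question. The determinant inequality is exact in rank one and the zeta inequality is sharp in every rank, but the passage to a pointwise bound in (2.2) loses the factor $(23t)^n$.
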